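\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amscd,mathrsfs}
\newcommand{\Z}{{\bf Z}}
\newcommand{\cNil}{\mathscr N\!il}
\newcommand{\Nil}{\mathit{Nil}}
\newcommand{\uNil}{\underline{\mathit{Nil}}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\rK}{\widetilde K}
\newcommand{\head}[1]{\par\bigskip\bigskip\noindent{\bf #1}\par\nopagebreak\medskip}
\newcommand{\lead}[1]{\par\medskip\noindent{\bf #1}\ }
\newenvironment{stmt}[1]{\lead{#1:}\slshape}{\par\medskip}
\newcommand{\cqfd}{\hfill$\square$\par\medskip}
\begin{document}

\begin{center}
{\bf Regular rings and Nil groups:\\ a counterexample and a sharp vanishing theorem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\lead{Abstract.} Vogel's Vanishing Theorem asserts that the Nil spectra of a regular, not necessarily coherent, ring are contractible. We show that this statement is false, already in degree $0$ and for a ring of weak dimension $2$. We then give a short proof of a corrected statement: over a ring of weak dimension at most $d$, the Nil groups vanish in all degrees $\geq\max(d-1,0)$. This bound is sharp for every $d\geq2$.

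\lead{Keywords:} Regular rings, weak dimension, Nil groups, coconnective ring spectra.

\lead{Mathematics Subject Classification (2020):} 19D35, 16E10

\head{Introduction.}

Let $A$ be a ring and $S$ an $A$-bimodule which is flat as a left module. Write $\cNil(A,S)$ for the exact category of pairs $(P,\theta)$, with $P$ a finitely generated projective right module and $\theta:P\to P\otimes_AS$ an $A$-linear map some iterate of which is zero. For $i\geq0$, the group $\Nil_i(A,S)$ is the cokernel of the split injection $K_i(A)\to K_i(\cNil(A,S))$ induced by $P\mapsto(P,0)$. These groups were introduced by Waldhausen [Wa], who proved their vanishing over regular coherent rings. Their meaning is given by the following result ([V1], Theorem 1), in which $K$ is non-connective K-theory.

\begin{stmt}{Theorem}
The groups $\Nil_i(A,S)$ are the homotopy groups in degrees $i\geq0$ of a spectrum $\uNil(A,S)$, and if $T$ is the tensor algebra of $S$ over $A$, there is a natural equivalence $K(T)\simeq K(A)\times\Sigma\,\uNil(A,S)$.
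\end{stmt}

By naturality we get, for $i\geq0$:
$$\Nil_i(A,S)\simeq\Coker\bigl(K_{i+1}(A)\to K_{i+1}(T)\bigr).\leqno(*)$$

Following Vogel, call $A$ right regular if the class of all right modules is the only class which contains the finitely generated projective modules, is closed under filtered colimits, and has the two-out-of-three property for short exact sequences. The main result of [V2], its Vanishing Theorem 2, is the following assertion:

\medskip
\noindent(VT)\quad{\sl If $A$ is right regular and $S$ is flat on the left, then $\uNil(A,S)$ is contractible.}
\medskip

The problem goes back to the manuscript [V0], and was studied as a conjecture by Bihler [B1], [B2]. We do not give a simpler proof of (VT), because (VT) is false.

\begin{stmt}{Theorem 1}
Over any field $k$ there is an algebra $A_0$ of weak dimension at most $2$, regular on both sides, such that $\Nil_0(A_0,A_0)\neq0$.
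\end{stmt}

The construction is elementary. It produces an element of square zero which is not a sum of commutators. By a theorem of Lenzing [Le], no such element exists in a noetherian ring of finite global dimension.

The same ring, with the infinite cyclic group, contradicts Theorem 3 and the Conjecture of [V2] on Whitehead spectra. Their special case with coefficients in $\Z$ is not disproved here, but its proof in [V2] depends on (VT).

One cannot repair (VT) by discarding finitely many degrees:

\begin{stmt}{Theorem 2}
The ring $A_m=A_0[t_1^{\pm1},\dots,t_m^{\pm1}]$ has weak dimension at most $m+2$, and $\Nil_m(A_m,A_m)\neq0$. The union $A_\infty$ of these rings is regular, and $\Nil_i(A_\infty,A_\infty)\neq0$ for all $i\geq0$.
\end{stmt}

What does hold is a quantitative form of (VT), with no coherence hypothesis.

\begin{stmt}{Vanishing Theorem 3}
Let $A$ be a ring of weak dimension at most $d$ and $S$ an $A$-bimodule, flat on the left. Then $\Nil_i(A,S)=0$ for all $i\geq\max(d-1,0)$.
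\end{stmt}

For instance $K_n(A)\to K_n(A[t])$ is bijective for $n\geq\max(d,1)$. By Theorem 2, the range cannot be enlarged when $d\geq2$. We prove nothing about negative degrees.

\medskip
To our knowledge these three theorems are new, but the proof of Theorem 3 uses several earlier ideas. Coconnective ring spectra with a condition on Tor-amplitude were studied by Burklund and Levy [BL] in the regular coherent case. Their relation with tensor algebras is due to Land and Tamme [LT2], and our main tool is the pullback theorem of [LT1]. An induction which lowers the K-theoretic degree, at the price of a more complicated differential algebra, is the plan of section 4 of [V2]. Our tower of ring spectra is a variant, over a fixed base ring, of Efimov's tower of deformed tensor algebras ([E], section 4). Efimov also found an abelian category with $NK_{-1}\neq0$ ([E], section 7); that example concerns categories and negative degrees, and is not used here. No result of [V2] is used in our proofs.

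\medskip
Section 1 contains the counterexample and proves Theorems 1 and 2. Section 2 computes $K_0$ for sufficiently coconnective ring spectra. Section 3 passes to higher degrees and proves Theorem 3.

\head{1. A regular ring with non-trivial Nil groups.}

\lead{Conventions:} Rings and their morphisms are unital, and modules are right modules unless otherwise stated. The weak dimension of a ring is the supremum of the flat dimensions of its modules; it is the same on both sides. We use Lazard's theorem [La]: a module $Z$ is flat if and only if it is a directed colimit of finitely generated free modules, if and only if every morphism from a finitely presented module to $Z$ factors through a finitely generated free module.

\begin{stmt}{1.1 Lemma}
If every finitely presented $A$-module has finite flat dimension, then $A$ is right regular. In particular a ring of finite weak dimension is regular on both sides.
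\end{stmt}

\lead{Proof:} A class as in the definition of regularity contains the flat modules, by Lazard's theorem. By two-out-of-three it contains the modules of finite flat dimension, hence the finitely presented modules. Every module is a filtered colimit of these.\cqfd

\lead{Definition:} A {\sl null triple} over a ring is a triple $(f,g,h)$ of finite matrices such that $fg$ and $gh$ are defined and zero. It {\sl factors} if there are finite matrices $\alpha,\beta$ with
$$g=\beta\alpha,\qquad f\beta=0,\qquad\alpha h=0.$$

\begin{stmt}{1.2 Lemma}
If every null triple over $A$ factors, then $A$ has weak dimension at most $2$.
\end{stmt}

\lead{Proof:} View matrices as morphisms between finitely generated free modules, and fix a matrix $f$. A morphism from a finitely presented module $\Coker(h)$ to $\Ker(f)$ is given by a matrix $g$ with $fg=0$ and $gh=0$. A factorization of $(f,g,h)$ factors this morphism through a finitely generated free module. So $\Ker(f)$ is flat, and $\Coker(f)$ has flat dimension at most $2$. Since ${\rm Tor}_3$ commutes with filtered colimits, it vanishes on all modules.\cqfd

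Let $k$ be a field. An augmentation of a $k$-algebra $R$ is a morphism of algebras $\varepsilon:R\to k$. A trace is a linear map $\tau:R\to k$ with $\tau(rs)=\tau(sr)$. The next lemma forces null triples to factor without destroying a given trace. The ring it constructs is the usual ring of a Morita context.

\begin{stmt}{1.3 Lemma}
Let $R$ be a $k$-algebra with an augmentation $\varepsilon$ and a trace $\tau$. There is a $k$-algebra $R'$ with an augmentation and a trace $\tau'$, and an injective morphism $\iota:R\to R'$, such that $\tau'\iota=\tau$ and every null triple over $R$ factors over $R'$.
\end{stmt}

\lead{Proof:} For each null triple $\lambda=(f,g,h)$ over $R$, take a symbol $w_i^\lambda$ for each row of $g$ and a symbol $v_j^\lambda$ for each column of $g$. Take two more symbols $w$ and $v$. Let $W$ be the left $R$-module generated by $w$ and all the $w_i^\lambda$, and $V$ the right $R$-module generated by $v$ and all the $v_j^\lambda$, with the relations
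$$\sum_if_{li}\,w_i^\lambda=0,\qquad\sum_jv_j^\lambda\,h_{jl}=0$$
for all $\lambda$ and $l$. Since $fg=0$ and $gh=0$, there is a morphism of $R$-bimodules $\langle\ ,\ \rangle:W\otimes_kV\to R$ such that
$$\langle w,v\rangle=1,\qquad\langle w_i^\lambda,v_j^\lambda\rangle=g_{ij},$$
and which is zero on all other pairs of generators. The formula
$$(y\otimes z)(y'\otimes z')=y\langle z,y'\rangle\otimes z'$$
defines an associative product on $V\otimes_RW$. Let $R'=k\oplus(V\otimes_RW)$ be obtained by adjoining a unit. It is augmented by the projection to $k$. Set
$$\tau'(1)=\tau(1),\qquad\tau'(y\otimes z)=\tau(\langle z,y\rangle).$$
This is well defined because $\tau$ is a trace. Its value on the product above is $\tau(\langle z',y\rangle\langle z,y'\rangle)$, which is symmetric in the two factors. So $\tau'$ is a trace.

The map $\rho(r)=vr\otimes w$ is multiplicative, and it is injective because $vR$ and $Rw$ are free direct summands. The idempotent $e=1-\rho(1)$ annihilates $\rho(R)$ on both sides, and $\tau'(e)=0$. Hence
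$$\iota(r)=\rho(r)+\varepsilon(r)e$$
defines an injective unital morphism with $\tau'\iota=\tau$.

Fix $\lambda=(f,g,h)$. Let $\beta_1$ be the column with entries $v\otimes w_i^\lambda$ and $\alpha_1$ the row with entries $v_j^\lambda\otimes w$. Then $\beta_1\alpha_1=\rho(g)$. We have $\iota(r)(v\otimes z)=v\otimes rz$ and $(y\otimes w)\iota(r)=yr\otimes w$, so the defining relations give $\iota(f)\beta_1=0$ and $\alpha_1\iota(h)=0$.

Over the field $k$, write $\varepsilon(g)=\beta_2\alpha_2$ with $\beta_2$ injective and $\alpha_2$ surjective. Then $\varepsilon(f)\beta_2=0$ and $\alpha_2\varepsilon(h)=0$. The matrices
$$\beta=\begin{pmatrix}\beta_1&\beta_2e\end{pmatrix},\qquad\alpha=\begin{pmatrix}\alpha_1\\ \alpha_2e\end{pmatrix}$$
therefore factor the triple $(\iota(f),\iota(g),\iota(h))$.\cqfd

\lead{Proof of Theorem 1:} Start with $R_0=k[x]/(x^2)$, with the augmentation $x\mapsto0$ and the trace given by $\tau(1)=0$, $\tau(x)=1$. Iterating Lemma 1.3 gives algebras $R_0\subset R_1\subset\cdots$ with compatible traces. Let $A_0$ be their union and $\tau$ its trace. A null triple over $A_0$ lies in some $R_n$ and factors over $R_{n+1}$. By Lemmas 1.2 and 1.1, $A_0$ has weak dimension at most $2$ and is regular on both sides.

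Let $(P,\theta)$ be an object of $\cNil(A_0,A_0)$. Write $P$ as a direct summand of a finitely generated free module, extend $\theta$ by zero, and apply $\tau$ to the sum of the diagonal entries. As usual for the Hattori--Stallings trace, the result $\tau(P,\theta)\in k$ is independent of the choices. It is additive on short exact sequences, since the underlying sequence of modules splits and the middle endomorphism is then block triangular. It vanishes on the objects $(P,0)$. We thus get a homomorphism
$$\tau:\Nil_0(A_0,A_0)\longrightarrow k.$$
Left multiplication by $x$ defines an object $(A_0,x)$, because $x^2=0$, and $\tau(A_0,x)=\tau(x)=1$.\cqfd

\begin{stmt}{1.4 Corollary}
Let $G$ be the infinite cyclic group. The assembly map $H_1(BG;K(A_0))\to K_1(A_0[G])$ is not onto. Hence Theorem 3 and the Conjecture of [V2] are false.
\end{stmt}

\lead{Proof:} By the Bass--Heller--Swan theorem the cokernel is the sum of two copies of $\Nil_0(A_0,A_0)$. The ring $\Z[G]$ is regular, and $G$, an HNN extension of the trivial group, belongs to the class $\overline{\rm Cl}$ of [V2]. Both statements would make the assembly map bijective.\cqfd

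\lead{1.5 Remark:} Finite global dimension does not rescue (VT). If $k$ is countable, so is $A_0$. A cyclic module then has a countable flat second syzygy, which has projective dimension at most $1$ [J]. So $A_0$ has global dimension at most $3$.

\lead{1.6 Remark:} The object $(A_0,x)$ contradicts Corollary 4.10 of [V2], on which the induction of that paper starts. The corollary rests on Lemma 4.8 there, which passes from admissible objects to their direct summands. In the proof of that lemma we see no reason for the lift $\psi$ to be compatible with the $\Lambda$-action on $H'$. The counterexample does not depend on this diagnosis.

\lead{Proof of Theorem 2:} For any ring $R$, each $R[t^{\pm1}]$-module $M$ fits in an exact sequence
$$0\to M\otimes_RR[t^{\pm1}]\to M\otimes_RR[t^{\pm1}]\to M\to0.$$
So adjoining $t^{\pm1}$ raises the weak dimension by at most $1$, and $A_m$ has weak dimension at most $m+2$.

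By the fundamental theorem ([We], V.8), $K_i(R)$ is a direct summand of $K_{i+1}(R[t^{\pm1}])$, naturally in $R$. Applying this to the inclusion of $R$ in a polynomial ring and using $(*)$, we find that $\Nil_i(R,R)$ is a direct summand of $\Nil_{i+1}(R[t^{\pm1}],R[t^{\pm1}])$. Hence $\Nil_m(A_m,A_m)\neq0$.

Each $A_m$ is a retract of $A_\infty$, so $\Nil_m(A_\infty,A_\infty)\neq0$. A finitely presented $A_\infty$-module, left or right, is induced from some $A_m$, over which $A_\infty$ is free. It therefore has finite flat dimension, and Lemma 1.1 applies.\cqfd

\head{2. Coconnective extensions.}

\lead{Conventions:} From now on $A$ is a fixed ordinary ring. Ring spectra are $E_1$-ring spectra, their modules are module spectra, and tensor products are derived [Lu]. Thus $A$-modules are complexes, and ordinary modules are called discrete. We write $[X,Y]$ for homotopy classes of module maps and $M[1]$ for the suspension. For a spectrum $M$, the notation $M\leq n$ means that $\pi_jM=0$ for $j>n$, and $M\geq n$ means that $\pi_jM=0$ for $j<n$. The K-theory of a ring spectrum is that of its perfect, or equivalently compact, modules. It commutes with filtered colimits of ring spectra [BGT].

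\medskip
A left $A$-module $N$ has {\sl amplitude $\leq m$} if $M\otimes_AN\leq m$ for every discrete right module $M$. In that case
$$M\leq n\ \Longrightarrow\ M\otimes_AN\leq n+m,$$
because $M$ is the colimit of its truncations $\tau_{\geq-j}M$, which are finite extensions of shifted discrete modules.

\lead{Definition:} Let $a\geq1$. An {\sl $a$-extension} of $A$ is a ring spectrum $C$ with morphisms $A\to C\to A$ composing to the identity, such that the fiber $I$ of $C\to A$ has amplitude $\leq-a$ as a left $A$-module. We write $\rK(C)$ for the fiber of $K(C)\to K(A)$, so that $K_i(C)=K_i(A)\oplus\rK_i(C)$.

\medskip
In this section $C$ is an $a$-extension. Note that $C\leq0$, so perfect $C$-modules are bounded above. For an $A$-module $M$ and a $C$-module $X$, set
$$FM=M\otimes_AC,\qquad UX=X\otimes_CA.$$
Both functors preserve colimits and perfect modules, and $UF$ is the identity.

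\begin{stmt}{2.1 Lemma}
Let $M\leq n$ be a right $C$-module, and $N$ a left $C$-module of amplitude $\leq m$ over $A$. Then $M\otimes_CN\leq n+m$.
\end{stmt}

\lead{Proof:} The skeletal filtration of the bar construction relative to $A$ is an exhaustive increasing filtration of $M\otimes_CN$ with layers
$$M\otimes_A(I[1])^{\otimes_Ap}\otimes_AN,\qquad p\geq0.$$
As $I[1]$ has amplitude $\leq0$, each layer is $\leq n+m$.\cqfd

\begin{stmt}{2.2 Lemma}
Let $X$ be a perfect $C$-module with $UX\geq0$.

1) For every $C$-module $N\leq-1$ we have $[X,N]=0$.

2) For every $A$-module $M\leq a-2$, the map $U:[X,FM]\to[UX,M]$ is onto.

3) If $UX=0$, then $X=0$.
\end{stmt}

\lead{Proof:} 1) Consider the fiber sequence of $C$-modules $N\otimes_CI\to N\to UN$. By Lemma 2.1 we have $UN\leq-1$, so $[X,UN]_C=[UX,UN]_A=0$. Thus every map $X\to N$ lifts to $N\otimes_CI$, which is $\leq-1-a$ by the same lemma. Repeating this, the map factors through a module $N'\leq-j$, with $j$ as large as we like. But $[X,N']=0$ once $j$ is large enough: this holds for shifts of $C$, and hence for all perfect modules.

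2) A map $UX\to M$ is the same as a map of $C$-modules $X\to M$, where $C$ acts on $M$ through $A$. The obstruction to lifting it along $FM\to M$ lies in $[X,M\otimes_AI[1]]$. This group is zero by 1), since $M\otimes_AI[1]\leq-1$.

3) Choose a shift $X'$ of $X$ with $X'\leq-1$. As $UX'=0$, part 1) gives $[X',X']=0$.\cqfd

\begin{stmt}{2.3 Lemma}
Suppose $A$ has weak dimension at most $d$, with $d\geq2$. Let $P'=(P_1\to P_0)$ be a morphism of finitely generated projective modules, with cokernel $M$. Then $M$ has a resolution which is the colimit of a directed system of complexes $Y_\lambda$ of finitely generated projective modules, concentrated in degrees $0,\dots,d$ and equal to $P'$ in degrees $0$ and $1$.
\end{stmt}

\lead{Proof:} Extend $P'$ to a resolution
$$0\to Z\to L_{d-1}\to\dots\to L_2\to P_1\to P_0$$
with each $L_j$ free (there is no $L_j$ if $d=2$). The module $Z$ is flat, so it is a directed colimit of finitely generated free modules $Q_\mu$. Fix bases of the $L_j$. An index $\lambda$ consists of an index $\mu$ and of finite subsets of these bases which span, together with $P'$, a subcomplex containing the image of $Q_\mu$. Let $Y_\lambda$ be this subcomplex with $Q_\mu$ added in degree $d$. Any $\mu$ and any finite subsets can be completed to an index, by enlarging the subsets from the top degree downwards. So the indices form a directed set, and the colimit is the given resolution.\cqfd

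\begin{stmt}{2.4 Proposition}
Suppose $A$ has weak dimension at most $d$, and $2\leq d\leq a$. Then $\rK_0(C)=0$.
\end{stmt}

\lead{Proof:} Let $X$ be a perfect $C$-module and $P=UX$. After a shift we have $0\leq P\leq n$ for some $n\geq0$. We show by induction on $n$ that the class of $X$ comes from $K_0(A)$.

If $n\leq a-2$, Lemma 2.2 lifts the identity of $P$ to a map $X\to FP$. Its fiber is perfect and is killed by $U$, so $X\simeq FP$.

Suppose now that $n\geq a-1$, and hence $n\geq d-1$. Represent $P$ by a finite complex of finitely generated projective modules in degrees $\geq0$. Let $P'$ be the subcomplex $P_1\to P_0$, let $M=\pi_0P$, and take the $Y_\lambda$ of Lemma 2.3. As $a\geq2$, Lemma 2.2 lifts the canonical map $P\to M$ to a map $X\to FM$. Since $X$ is compact and $FM$ is the colimit of the $FY_\lambda$, this map factors through some
$$\psi:X\longrightarrow FY_\lambda.$$
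The restriction of $U\psi$ to $P'$ and the inclusion $P'\subset Y_\lambda$ have the same image in $[P',M]$. Since $P'$ is compact, we may increase $\lambda$ so that they are homotopic. Then $U\psi$ is bijective on $\pi_0$ and onto on $\pi_1$. The fiber $X'$ of $\psi$ therefore satisfies
$$1\leq UX'\leq\max(n,d-1)=n.$$
The induction hypothesis applies to $X'[-1]$, and the class of $X$ is the sum of the classes of $X'$ and $FY_\lambda$.\cqfd

\head{3. The Vanishing Theorem.}

We use the following theorem of Land and Tamme ([LT1], Main Theorem and section 1).

\begin{stmt}{3.1 Theorem}
Let $C$ be the pullback of two morphisms of ring spectra $B'\to B\leftarrow B''$. The pullback square factors as a commutative square of ring spectra
$$\begin{CD}C@>>>B''\\ @VVV @VVV\\ B'@>>>D\end{CD}$$
followed by a morphism $D\to B$, in such a way that $K$ takes this square to a cartesian square and the multiplication map $B'\otimes_CB''\to D$ is an equivalence.
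\end{stmt}

Below, quotients such as $B/A$ denote cofibers.

\begin{stmt}{3.2 Lemma}
Let $A\to B'\to B$ be morphisms of ring spectra such that the fiber $J$ of $B'\to B$ has amplitude $\leq-c$, with $c\geq1$. Apply Theorem 3.1 with $B''=A$. Then $C$ is a $c$-extension of $A$, and:

1) if $\rK_{i-1}(C)=0$, the map $K_i(B')\to K_i(D)$ is onto;

2) the map $D\to B$ has a section $\sigma$ as a map of $A$-bimodules, and $B'\to D$ is the composite of $B'\to B$ and $\sigma$;

3) the fiber of $D\to B$ is $(B/A)\otimes_CJ[1]$, as a left $A$-module.
\end{stmt}

\lead{Proof:} The morphism $A\to B'$ defines a section of the projection $C\to A$, whose fiber is $J$. So $C$ is a $c$-extension. The cofiber of $K(B')\to K(D)$ is that of $K(C)\to K(A)$, namely $\Sigma\rK(C)$. This gives 1).

As a square of $C$-bimodules, the pullback square is also a pushout. The square of Theorem 3.1 then defines a map of $C$-bimodules $\sigma:B\to D$ with the properties in 2).

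The fiber of $D\to B$ is the cofiber of $\sigma$, which is the total cofiber of the square of Theorem 3.1. That square is the tensor product over $C$ of the arrows $C\to B'$ and $C\to A$, so its total cofiber is $(B'/C)\otimes_C(A/C)$. Finally $B'/C\simeq B/A$ and $A/C\simeq J[1]$.\cqfd

\begin{stmt}{3.3 Theorem}
Suppose $A$ has weak dimension at most $d$, with $d\geq2$, and let $B$ be an $a$-extension of $A$. Then $\rK_i(B)=0$ for all $i\geq\max(d-a,0)$.
\end{stmt}

\lead{Proof:} We argue by induction on $i$, for all $a$ and $B$ at once. The case $i=0$ is Proposition 2.4. Let $i\geq1$ and $i+a\geq d$. By induction, $\rK_{i-1}$ vanishes on all $(a+1)$-extensions.

We construct morphisms of ring spectra
$$A=B_0\to B_1\to B_2\to\dots\to B$$
such that the fiber $J_n$ of $B_n\to B$ has amplitude $\leq-a-1$. This holds for $J_0=(B/A)[-1]$. Given $B_n$, apply Lemma 3.2 with $B'=B_n$ and set $B_{n+1}=D$. For a discrete $A$-module $M$, part 3) gives
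$$M\otimes_AJ_{n+1}\simeq\bigl(M\otimes_A(B/A)\bigr)\otimes_CJ_n[1].$$
The first factor is $\leq-a$ and the second has amplitude $\leq-a$. By Lemma 2.1 the product is $\leq-2a\leq-a-1$, as required.

At each step $C$ is an $(a+1)$-extension, so $K_i(B_n)\to K_i(B_{n+1})$ is onto by part 1). By part 2), the map $\pi_*B_n\to\pi_*B$ is onto for $n\geq1$ and its kernel dies in $\pi_*B_{n+1}$. Hence $B$ is the colimit of the $B_n$, and $K_i(A)\to K_i(B)$ is onto.\cqfd

Rings of weak dimension at most $1$ need a separate argument in degree $0$. In the next two lemmas modules are discrete, $S$ is flat on the left, and identity factors are omitted from tensor products of maps. The first lemma is the well-known invariance under shift equivalence (compare [DKR]).

\begin{stmt}{3.4 Lemma}
Let $P$ and $Q$ be finitely generated projective, and let $\alpha:P\to Q\otimes_AS$ and $\beta:Q\to P$ be morphisms such that $\beta\alpha$ is nilpotent. Then $(P,\beta\alpha)$ and $(Q,\alpha\beta)$ have the same class in $\Nil_0(A,S)$.
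\end{stmt}

\lead{Proof:} On $P\oplus Q$ set $\Theta(p,q)=(0,\alpha(p+\beta q))$. The map $(p,q)\mapsto p+\beta q$ is a morphism onto $(P,\beta\alpha)$ with kernel isomorphic to $(Q,0)$. In particular $\Theta$ is nilpotent. On the other hand $(Q,\alpha\beta)$ is a subobject, with quotient $(P,0)$.\cqfd

\begin{stmt}{3.5 Lemma}
If $A$ has weak dimension at most $1$, then $\Nil_0(A,S)=0$.
\end{stmt}

\lead{Proof:} Let $(P,\theta)$ satisfy $\theta^n=0$. We show by induction on $n$ that its class is zero, the case $n=1$ being clear. Let $n\geq2$. Since $S$ is flat on the left, $\theta(P)$ lies in $\Ker(\theta^{n-1})\otimes_AS$, and hence in $L\otimes_AS$ for a finitely generated submodule $L$ of $\Ker(\theta^{n-1})$.

As a submodule of $P$, the module $L$ is flat. Write it as a directed colimit of finitely generated free modules $Q_\mu$, and lift $\theta:P\to L\otimes_AS$ to a map $\alpha:P\to Q_\mu\otimes_AS$. The map
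$$\alpha\,\theta^{n-2}:L\longrightarrow Q_\mu\otimes_AS^{\otimes(n-1)}$$
becomes zero in the colimit $L\otimes_AS^{\otimes(n-1)}\subset P\otimes_AS^{\otimes(n-1)}$, where it is the restriction of $\theta^{n-1}$. Since $L$ is finitely generated, it is zero after increasing $\mu$.

Let $\beta$ be the composite $Q_\mu\to L\subset P$. Then $\beta\alpha=\theta$ and $(\alpha\beta)^{n-1}=\alpha\theta^{n-2}\beta=0$. Lemma 3.4 and the induction hypothesis finish the proof.\cqfd

\lead{Proof of Theorem 3:} By Lemma 3.5 it is enough to treat the case $d\geq2$. Let $i\geq d-1$ and let $T$ be the tensor algebra of $S$. The bimodule $T/A$ is flat on the left, so the fiber $(T/A)[-1]$ of $A\to T$ has amplitude $\leq-1$. Apply Lemma 3.2 with $B'=A$ and $B=T$. We get a $1$-extension $C$ and morphisms $A\to D\to T$. Theorem 3.3 gives $\rK_i(C)=0$, so $K_{i+1}(A)\to K_{i+1}(D)$ is onto.

The filtration in the proof of Lemma 2.1, applied to $D\simeq A\otimes_CA$, has the discrete layers $(T/A)^{\otimes_Ap}$. Thus $D$ is an ordinary ring. The restriction to $S$ of the bimodule section $\sigma:T\to D$ extends to a ring morphism $T\to D$ under $A$. Its composite with $D\to T$ is the identity on $A$ and on $S$, hence on $T$. So $K_{i+1}(D)\to K_{i+1}(T)$ is onto as well.

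Therefore $K_{i+1}(A)\to K_{i+1}(T)$ is onto, and $\Nil_i(A,S)=0$ by $(*)$.\cqfd

\lead{3.6 Remark:} Suppose instead that $A$ is right regular coherent, of any weak dimension. The module $M$ in the proof of Proposition 2.4 is then perfect and can be used in place of $Y_\lambda$, so that proposition holds for all $a\geq2$. The argument above, with $d=2$, then recovers Waldhausen's vanishing of $\Nil_i(A,S)$ for $i\geq1$.

\head{References:}

\begin{list}{}{\leftmargin 44pt \labelsep 8pt \labelwidth 36pt \itemsep 0pt}
\item[{[B1]}] F. Bihler, {\sl Vogel's notion of regularity for non-coherent rings}, arXiv:math/0612569.
\item[{[B2]}] F. Bihler, {\sl Vanishing of the KNil groups: localization methods}, arXiv:math/0702320.
\item[{[BGT]}] A. Blumberg, D. Gepner and G. Tabuada, {\sl A universal characterization of higher algebraic K-theory}, Geom. Topol. {\bf 17} (2013), 733--838.
\item[{[BL]}] R. Burklund and I. Levy, {\sl On the K-theory of regular coconnective algebras}, Selecta Math. {\bf 29} (2023), arXiv:2112.14723.
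\item[{[DKR]}] J. F. Davis, Q. Khan and A. Ranicki, {\sl Algebraic K-theory over the infinite dihedral group: an algebraic approach}, Algebr. Geom. Topol. {\bf 11} (2011), arXiv:0803.1639.
\item[{[E]}] A. I. Efimov, {\sl Theorem of the heart for Weibel's homotopy K-theory}, arXiv:2603.08653.
\item[{[J]}] C. U. Jensen, {\sl On homological dimensions of rings with countably generated ideals}, Math. Scand. {\bf 18} (1966), 97--105.
\item[{[La]}] D. Lazard, {\sl Autour de la platitude}, Bull. Soc. Math. France {\bf 97} (1969), 81--128.
\item[{[Le]}] H. Lenzing, {\sl Nilpotente Elemente in Ringen von endlicher globaler Dimension}, Math. Z. {\bf 108} (1969), 313--324.
\item[{[LT1]}] M. Land and G. Tamme, {\sl On the K-theory of pullbacks}, Ann. of Math. {\bf 190} (2019), 877--930.
\item[{[LT2]}] M. Land and G. Tamme, {\sl On the K-theory of pushouts}, arXiv:2304.12812.
\item[{[Lu]}] J. Lurie, {\sl Higher Algebra}, 2017.
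\item[{[V0]}] P. Vogel, {\sl Nil-groups and regularity}, manuscript, ca.\ 1990, posted with a note by A. Ranicki (2009).
\item[{[V1]}] P. Vogel, {\sl Algebraic K-theory of generalized free products and functors Nil}, J. Pure Appl. Algebra {\bf 225} (2021), 106488.
\item[{[V2]}] P. Vogel, {\sl Regular exact categories and algebraic K-theory}, arXiv:2504.08488.
\item[{[Wa]}] F. Waldhausen, {\sl Algebraic K-theory of generalized free products}, Ann. of Math. {\bf 108} (1978), 135--256.
\item[{[We]}] C. Weibel, {\sl The K-book}, Graduate Studies in Mathematics {\bf 145}, Amer. Math. Soc., 2013.
\end{list}
\end{document}
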